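\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{main}{Theorem}

\newcommand{\CP}{\mathbf{CP}^{\,2}}
\newcommand{\CPb}{\overline{\mathbf{CP}}^{\,2}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\z}{\zeta}
\newcommand{\ve}{\varepsilon}
\newcommand{\df}{\operatorname{def}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title[$4$-Manifolds without Smooth $\Z_p$-Actions]
{Simply Connected $4$-Manifolds without Smooth $\Z_p$-Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}\label{intro}

In the topological category a simply connected $4$-manifold has many
symmetries. Edmonds \cite{E1} proved that for each odd prime $p$ the group
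$\Z_p$ acts nontrivially on every closed simply connected $4$-manifold, and that
for $p>3$ the action can be taken to be locally linear. A natural problem is to
decide whether this remains true for smooth actions on smooth manifolds. (See
\cite{E2,C} for surveys of smooth actions in dimension $4$.) We shall show that
it fails for every odd prime, and in fact for any finite set of odd primes at
once.

\begin{main}\label{mainthm}
Let $N$ be a positive integer. If $h$ is sufficiently large and has no odd prime
divisor $\le N$, then there are infinitely many pairwise nondiffeomorphic
symplectic $4$-manifolds homeomorphic to
\[ (2h+1)\CP\#(2h+13)\CPb , \]
none of which has a diffeomorphism of odd prime order $p\le N$.
\end{main}

\noindent No assumption is made about the fixed point set or about the action on
homology, and the diffeomorphism need not preserve a symplectic form. With their
standard smooth structures the same manifolds carry effective actions of the
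$2$-torus.

Gauge theory has often been used to rule out particular actions. Fang \cite{Fa}
and Nakamura \cite{N} proved mod $p$ vanishing theorems for the Seiberg-Witten
invariants of a manifold with a $\Z_p$-action, and nonsmoothable locally linear
actions were found by Liu and Nakamura \cite{LN} and by Kiyono \cite{Ki}. The
work closest to ours is that of Chen and Kwasik \cite{CK}. They performed knot
surgery on three tori in the $K3$ surface so as to restrict the action of a
finite group on homology, and they showed that several of the symmetries of the
standard $K3$ surface are lost. We borrow this use of knot surgery. These
arguments leave other actions of $\Z_p$ untouched, notably homologically trivial
ones. As far as we know, there was no odd prime $p$ for which a closed simply
connected smooth $4$-manifold without a smooth $\Z_p$-action was known.

Theorem~\ref{mainthm} falls short of producing a simply connected $4$-manifold
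with no periodic diffeomorphisms at all, which is the smooth $4$-dimensional case
of a question of Raymond and Schultz (cf.\ \cite{P}). We exclude neither
involutions nor primes which are large compared with the second Betti number.

Our manifolds have a large box of basic classes, whose edges span an isotropic
lattice of nearly half the rank of $H^2$. If $\Z_p$ acts, then for each class in
the box some eigenvalue of the generator must occur in the index of the Dirac
operator with a multiplicity lying in a fixed short interval. On the other hand,
the index theorem writes these multiplicities as sums over the fixed points, with
terms that oscillate as the class moves through the box. We shall see that the
two facts are compatible only if almost all the isolated fixed points cancel in
pairs. The $G$-signature theorem then bounds the self-intersections of the fixed
surfaces, and for a suitable class in the box all the multiplicities turn out to
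be too small.

The manifolds are built in \S\ref{topology}, where their Seiberg-Witten
invariants are also calculated. The interval of multiplicities is obtained in
\S\ref{index}. In \S\ref{basicsec} we state a general nonexistence criterion,
Theorem~\ref{basic}, deduce Theorem~\ref{mainthm} from it, and study the fixed
point set. The algebra needed to pair off the fixed points occupies
\S\ref{cancel}, and the proof of the criterion is completed in \S\ref{finish}.

\section{The Construction of the Manifolds}\label{topology}

Let $X$ be a closed oriented simply connected smooth $4$-manifold with $b^+>1$.
We identify $H^2(X;\Z)$ with $H_2(X;\Z)$ and a spin$^c$ structure with its first
Chern class. A class $\kappa$ is {\em basic} if $SW_X(\kappa)\ne0$. Basic classes
satisfy $\kappa^2\ge 2e(X)+3\sign(X)$, and $X$ has {\em simple type} if equality
always holds. We shall use the following standard facts about a basic class
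$\kappa$ and a closed connected oriented surface $S\subset X$ of genus $g(S)$.

\begin{thm}[\cite{KM,MST,OS,FS1}]\label{adj}
If $g(S)\ge1$, and either $S^2\ge0$ or $X$ has simple type, then
\[ S^2+|\kappa\cdot S|\le 2g(S)-2 . \]
If $S$ is a sphere and $[S]\ne0$, then $S^2<0$.
\end{thm}

\noindent By adding a trivial handle to $S$ we see that when $X$ has simple type,
\begin{equation}\label{weakadj}
 S^2+|\kappa\cdot S|\le 2g(S)
\end{equation}
in every genus.

We start from a manifold with many disjoint tori. It is made by symplectic sum
\cite{G} and Luttinger surgery \cite{ADK}, in a manner familiar from the
construction of small exotic manifolds (cf.\ \cite{BK}). Take a plane quartic
whose only singularity is one node, and blow up the node and twelve other points
of the curve. The proper transform is a curve $F$ of genus $2$ and square $0$ in
$Y=\CP\#13\CPb$. Some exceptional sphere meets $F$ once, so $Y\setminus F$ is
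simply connected. A general line through the node gives a sphere $R\subset Y$ of
square $0$ which meets $F$ in two positive points.

Let $a_1,b_1,a_2,b_2$ be standard curves on $F$, chosen to miss $R$, and let
$a_1^i$, $a_2^i$ ($1\le i\le 2h$) be disjoint parallel copies of $a_1$, $a_2$.
Let $\gamma_1,\dots,\gamma_{2h}$ be standard curves on a surface $\Sigma$ of
genus $h\ge1$; their complement is connected. Choose a curve $\gamma_i^*$ which
meets $\gamma_i$ once and misses the other $\gamma_j$. In $F\times\Sigma$ the
$4h$ tori
\[ T_i=a_1^i\times\gamma_i,\qquad L_i=a_2^i\times\gamma_i \]
are disjoint and Lagrangian. Each has a dual torus,
$T_i^*=b_1\times\gamma_i^*$ or $L_i^*=b_2\times\gamma_i^*$, which meets it once
and misses the other $4h-1$. Let $Z$ be the symplectic sum of $Y$ and
$F\times\Sigma$ along $F$ and a fiber $F\times\{\text{pt}\}$ disjoint from all
these tori. Let $X_h$ be the symplectic manifold obtained from $Z$ by Luttinger
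surgery on each $L_i$, where the curve killed is the product of the meridian and
the Lagrangian pushoff of $\gamma_i$.

\begin{lem}\label{pi1}
Both $X_h$ and $X_h\setminus\bigcup T_i$ are simply connected, and
$b^+(X_h)=2h+1$, $b^-(X_h)=2h+13$.
\end{lem}

\begin{proof}
Since $Y\setminus F$ is simply connected, $\pi_1(Z)=\pi_1(\Sigma)$. Let $Z^*$ be
the complement of the $4h$ tori in $Z$. The meridian of each torus bounds the
punctured dual torus. It is therefore conjugate to a commutator, one of whose
entries is a loop $b_k\times\{q\}$ with $q\notin\bigcup\gamma_j$. By moving $q$
in the complement of the $\gamma_j$ we can carry this loop through $Z^*$ into
$Y\setminus F$, where it is nullhomotopic. So all the meridians are trivial, and
$\pi_1(Z^*)=\pi_1(\Sigma)$. The surgery on $L_i$ kills $\gamma_i$, which proves
the first assertion. The second follows from $e(X_h)=16+(4h-4)+4$ and
$\sign(X_h)=-12$.
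\end{proof}

\begin{lem}\label{onebasic}
The manifold $X_h$ has exactly two basic classes $\pm K$. They satisfy
$SW_{X_h}(\pm K)\in\{1,-1\}$, $K^2=2e+3\sign=8h-4$, and $K\cdot T_i=0$.
\end{lem}

\begin{proof}
The twice punctured sphere $R$ and two punctured copies of $\Sigma$ fit together
to form a surface $R'\subset X_h$ of genus $2h$ and square $0$, with
$R'\cdot F=2$. Both $F$ and $R'$ miss the tori $T_i$ and $T_i^*$. The classes
$T_i,T_i^*,F,R'$ thus span a nondegenerate subspace of type $(2h+1,2h+1)$, whose
orthogonal complement is negative definite. If $\kappa$ is basic,
Theorem~\ref{adj} gives $\kappa\cdot T_i=\kappa\cdot T_i^*=0$,
$|\kappa\cdot F|\le2$, and $|\kappa\cdot R'|\le 4h-2$. Hence
\[ 8h-4\le\kappa^2\le(\kappa\cdot F)(\kappa\cdot R')\le 8h-4 . \]
Equality forces $\kappa=\pm K$, where $K=R'+(2h-1)F$. By Taubes' theorem
\cite{T1} the canonical class and its negative have invariant $\pm1$.
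\end{proof}

Now choose distinct integers $n_1,\dots,n_{2h}\ge(2h)^2$. Let $X_h(\mathbf n)$ be
the result of knot surgery on each $T_i$ using the $(2,2n_i+1)$ torus knot. We
recall the theorem of Fintushel and Stern \cite{FS2} (see \cite{FS3,T2} for this
generality). Knot surgery on a torus $T$ of square $0$ with simply connected
complement preserves simple connectivity and the intersection form, and it
multiplies $\sum_\kappa SW(\kappa)e^\kappa$ by $\Delta(e^{2T})$, where $\Delta$
is the symmetrized Alexander polynomial. If $T$ is symplectic and the knot is
fibered, the result is symplectic.

By Lemma~\ref{pi1} we may apply this to the $T_i$ one after another. They are
Lagrangian and linearly independent, so a small perturbation of the symplectic
form makes them all symplectic \cite{G}. Our knots are fibered and have
$\Delta(t)=\pm\sum_{|k|\le n_i}(-t)^k$. Since the signature is $-12$, the
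intersection form is odd, and with Freedman's theorem \cite{Fr} we get:

\begin{prop}\label{box}
The manifold $X_h(\mathbf n)$ is symplectic, has simple type, and is homeomorphic
to $(2h+1)\CP\#(2h+13)\CPb$. Its basic classes are
\[ \pm K+2\sum_{i=1}^{2h}y_iT_i,\qquad y_i\in\Z,\quad |y_i|\le n_i , \]
and each has invariant $\pm1$. The $T_i$ form a basis of a primitive isotropic
sublattice orthogonal to $K$. \qed
\end{prop}

\begin{cor}\label{fixes}
A diffeomorphism of $X_h(\mathbf n)$ of odd order fixes the classes $K$ and
$T_1,\dots,T_{2h}$.
\end{cor}

\begin{proof}
It preserves the orientation, and hence the convex hull of the basic classes.
This is a parallelepiped with edge vectors $\pm2K$ and $\pm4n_iT_i$. Only
$\pm2K$ have nonzero square, and the divisibilities $4n_i$ are distinct. So each
of $K$, $T_i$ is preserved up to sign, and the signs are $+$ because the order is
odd.
\end{proof}

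\section{The Equivariant Index of a Basic Class}\label{index}

{}From now on $p$ is an odd prime, $\z=e^{2\pi i/p}$, and $G=\Z_p$ acts smoothly
and nontrivially on the simply connected manifold $X$, with generator $g$. Fix an
invariant metric, and write $b^+=2m-1$.

The action lifts to any line bundle or spin$^c$ structure whose first Chern class
is invariant. Indeed, choose a connection with invariant curvature (on the
determinant line, in the second case). Since $X$ is simply connected, the lifts
of elements of $G$ which preserve this connection form a central extension of $G$
by $S^1$, and every such extension splits. Equivariant line bundles are
classified by $H^2_G(X;\Z)$, and the kernel of $H^2_G(X;\Z)\to H^2(X;\Z)$ comes
from $H^2(BG;\Z)$. So up to isomorphism two lifts differ by a character of $G$.

Once a lift to a spin$^c$ structure $\kappa$ is chosen, the index of the Dirac
operator is a virtual representation of $G$. Let $k_j$ ($j\in\Z_p$) be the
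multiplicity in it of the eigenvalue $\z^j$ of $g$. If $\kappa^2=2e+3\sign$, then
$\sum_jk_j=m$.

\begin{prop}\label{window}
Suppose that $G$ acts trivially on $H^+(X;\R)$ and that $m\not\equiv1\pmod p$.
Let $\kappa$ be an invariant class with $\kappa^2=2e+3\sign$ and
$SW_X(\kappa)\not\equiv0\pmod p$. Then for some $j$,
\[ m\le k_j\le m+p-2 . \]
\end{prop}

\noindent The lower bound is Fang's vanishing theorem \cite{Fa}. The upper bound
comes from the reduced power $\mathcal P^1$, like the bound on the dimensions of
moduli spaces in \cite{KKNY}. We need both for the same $j$, so we give a proof.
Localization arguments of this kind are developed in general by Baraglia
\cite{Ba}.

\begin{proof}
Let $\Gamma=S^1\times G$. Finite dimensional approximation of the monopole map
\cite{BF}, carried out equivariantly \cite{Fa,Ba}, gives a $\Gamma$-map of
one-point compactifications
\[ f:(E\oplus W)^+\to(E'\oplus W\oplus\R^{b^+})^+ \]
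which is the inclusion on $W^+$. Here $E$ and $E'$ are complex representations on
which $S^1$ acts by scalars, $E-E'$ is the index of the Dirac operator, $W$ is a
real representation of $G$, and $\Gamma$ acts trivially on $\R^{b^+}=H^+$. Let
$E_j$, $E_j'$ be the $\z^j$-eigenspaces of $g$, of dimensions $d_j$, $d_j'$, and
let $d=\dim E$. Then $k_j=d_j-d_j'$ and $\dim E'=d-m$.

Collapse the complement of a small ball about a nonzero point of $\R^{b^+}$. This
turns $f$ into a $\Gamma$-map
\[ \bar f:(E\oplus W)^+/W^+\to(E'\oplus W\oplus\R^{b^+})^+ , \]
whose domain is the Thom space of $W\oplus\R$ over the unit sphere $S(E)$. Use
Borel cohomology with coefficients in $\F_p$. The pullback of the Thom class is
$\theta$ times the Thom class, for some $\theta$ of degree $2(d-1)$ in
\[ H^{\mathrm{even}}_\Gamma(S(E))=\F_p[x,z]\Big/\prod_j(x+jz)^{d_j} . \]
Here $x$ and $z$ are the generators of $H^2(BS^1)$ and $H^2(BG)$. We regard
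$\theta$ as a homogeneous polynomial of degree $d-1$. Setting $z=0$ forgets the
action of $G$, and so by \cite[\S3]{BF} the coefficient of $x^{d-1}$ is
$\pm SW_X(\kappa)$. Thus $\theta\ne0$. Since its degree is less than $d$, there
is a $j$ for which $(x+jz)^{d_j}$ does not divide $\theta$. In other words,
$\theta$ restricts nontrivially to $S(E_j)$.

Let $G_j\subset\Gamma$ be generated by $(\z^{-j},g)$, so that
$\Gamma=S^1\times G_j$. On $G_j$-fixed sets, $\bar f$ restricts to an $S^1$-map
\[ (E_j\oplus W^G)^+/(W^G)^+\to(E'_j\oplus W^G\oplus\R^{b^+})^+ . \]
In the same way this defines a class
\[ \theta_j=\beta\,t^{\,d_j'+m-1}\in H^*_{S^1}(S(E_j))=\F_p[t]/(t^{d_j}),
\qquad\beta\in\F_p . \]
Restricting the Thom classes to the fixed sets, we find that in
$H^*_\Gamma(S(E_j))$
\[ \theta\cdot e(W/W^G)=\theta_j\cdot e(E'/E_j')\cdot e(W/W^G) . \]
The Euler class $e(W/W^G)$ is a nonzero multiple of a power of $z$, and is not a
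zero divisor. Hence $\theta_j\ne0$. This says that $\beta\ne0$ and
$d_j'+m-1<d_j$, so $k_j\ge m$.

The operation $\mathcal P^1$ multiplies the $S^1$-equivariant Thom class of
$E_j'$ by $d_j't^{p-1}$, and it kills the Thom class of a trivial representation.
So $\mathcal P^1\theta_j=d_j't^{p-1}\theta_j$. Directly,
$\mathcal P^1\theta_j=(d_j'+m-1)t^{p-1}\theta_j$. Therefore
$(m-1)\beta\,t^{\,d_j'+m+p-2}=0$, and $k_j\le m+p-2$.
\end{proof}

\section{The Basic Nonexistence Theorem}\label{basicsec}

Our criterion involves only the intersection form and the Seiberg-Witten
invariant.

\begin{thm}\label{basic}
For each odd prime $p$ and each integer $c\ge0$ there is an $r_0$ with the
following property. Let $X$ be a closed simply connected $4$-manifold of simple
type with $b^+=2m-1>1$. Let $K,T_1,\dots,T_r\in H^2(X;\Z)$, $r\ge r_0$, and
suppose that
\begin{enumerate}
\item[(a)] the $T_i$ form a basis of a primitive isotropic sublattice $I$
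orthogonal to $K$;
\item[(b)] $b^+\le r+1$, \ $b_2\le2r+c$, \ and $m\not\equiv1\pmod p$;
\item[(c)] $SW_X(K+2\sum y_iT_i)\not\equiv0\pmod p$ for all integers $y_i$ with
$|y_i|\le r^2$.
\end{enumerate}
Then no diffeomorphism of $X$ of order $p$ fixes $K$ and all the $T_i$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By Proposition~\ref{box}, $X_h(\mathbf n)$ satisfies (a)--(c) with $r=2h$,
$c=14$, and $m=h+1$, for each odd prime $p$ not dividing $h$. Take $h$ so large
that $2h\ge r_0$ for all odd primes $p\le N$. Then Corollary~\ref{fixes} and
Theorem~\ref{basic} exclude diffeomorphisms of these orders. The number
$2\prod(2n_i+1)$ of basic classes is unbounded as $\mathbf n$ varies, so
infinitely many of the $X_h(\mathbf n)$ are distinct.
\end{proof}

The rest of the paper is devoted to Theorem~\ref{basic}. Suppose that $g$ is a
diffeomorphism of order $p$ which fixes $K$ and the $T_i$. The letter $C$ will
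stand for various positive constants which depend only on $p$ and $c$, and we
always assume that $r$ is large compared with $p$ and $c$.

\begin{lem}\label{homology}
The invariant lattice $H^2(X;\Z)^G$ has corank at most $c$, the group $G$ acts
trivially on $H^+$, and $|\sign(g^q,X)|\le c$ for all $q$.
\end{lem}

\begin{proof}
The invariant subspace of $H^2(X;\R)$ is nondegenerate and contains the isotropic
subspace $I\otimes\R$. Hence it contains a nondegenerate subspace of type
$(r,r)$, whose orthogonal complement in $H^2(X;\R)$ has dimension at most $c$.
This gives the first and last statements. It also shows that the nontrivial part
of $H^+$ has dimension at most $b^+-r\le1$. But that dimension is even, since $p$
is odd.
\end{proof}

The fixed point set $X^G$ consists of isolated points $P_1,\dots,P_n$ and
orientable surfaces $S_1,\dots,S_s$, which we orient. Let $\gamma$ be the sum of
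the genera of the $S_l$. The Smith inequality \cite{Br} and the Lefschetz formula
give
\begin{equation}\label{smith}
 n+2s+2\gamma\le b_2+2\le 2r+c+2,\qquad n+2s-2\gamma\ge b_2+2-2c .
\end{equation}
In particular $\gamma\le c/2$, and $X^G$ has more than one component.

Near $P_i$ there are oriented complex coordinates in which $g$ is
$\operatorname{diag}(\z^{a_i},\z^{b_i})$. Put $\df_i=\df(a_i,b_i)$, where
\[ \df(a,b)=-\sum_{q=1}^{p-1}\cot\frac{\pi qa}{p}\,\cot\frac{\pi qb}{p} . \]
This function is symmetric, is odd in each variable, and is unchanged when both
variables are multiplied by the same unit mod $p$. Summing the $G$-signature
formula \cite{AS} over the nontrivial elements of $G$ yields
\[ \sum_{q=1}^{p-1}\sign(g^q,X)=\sum_i\df_i+\frac{p^2-1}{3}\sum_lS_l^2 . \]
The left side is bounded by Lemma~\ref{homology}, and by \eqref{weakadj} the
positive terms $S_l^2$ add up to at most $2\gamma$. Using \eqref{weakadj} once
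more, we conclude that for every basic class $\kappa$
\begin{equation}\label{surfbound}
 \sum_l\big(|S_l^2|+|\kappa\cdot S_l|\big)\le C\Big(1+\Big|\sum_i\df_i\Big|\Big).
\end{equation}

\begin{lem}\label{surfaces}
Each $S_l$ is orthogonal to $I$, and $s\le2c$.
\end{lem}

\begin{proof}
By \eqref{smith}, the right side of \eqref{surfbound} is at most $Cr$. Taking
$\kappa=K\pm2r^2T_i$ we get $2r^2|T_i\cdot S_l|\le Cr$. So $T_i\cdot S_l=0$ when
$r$ is large.

Next, $[S_l]\ne0$. For there is an equivariant line bundle with an invariant
section vanishing transversally along $S_l$ and nowhere else. The group acts
nontrivially on its fibers over $S_l$ and trivially on its fibers over the other
components of $X^G$. So it is not the product of $X$ with a character, and its
Chern class $[S_l]$ is nonzero. By Theorem~\ref{adj}, the spheres among the $S_l$
have negative square. Being disjoint, they are independent in $I^\perp/I$, which
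has rank at most $c$. There are at most $\gamma$ other surfaces.
\end{proof}

Choose a lift of the action to the line bundle with Chern class $T_i$, for each
$i$. Taking tensor products, we obtain an equivariant line bundle $\mathcal L_y$
for each $y\in I$. Say that $g$ acts on its fiber over $P_i$ by $\z^{\ell_i(y)}$
and on its fibers over $S_l$ by $\z^{\lambda_l(y)}$. The $\ell_i$ and $\lambda_l$
are linear forms on the $\F_p$-vector space $V=I/pI$.

\begin{lem}\label{rank}
At least $r-3c$ of the forms $\ell_1,\dots,\ell_n$ are linearly independent.
\end{lem}

\begin{proof}
Suppose that all the $\ell_i$ and $\lambda_l$ vanish on $y\in I$. Since
$y\cdot S_l=0$, the bundle $\mathcal L_y$ is equivariantly trivial on an
invariant tubular neighborhood of $X^G$. Let $X^*$ be the closed complement of
this neighborhood. Then $\mathcal L_y$ descends to a bundle on $X^*/G$ which is
trivialized over the boundary. Any invariant class $y'$ is the Chern class of an
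equivariant bundle, which also descends to $X^*/G$. It follows that
$y\cdot y'\equiv0\pmod p$.

Now $H^2(X;\Z)^G$ is primitive of corank at most $c$, and the intersection form
is unimodular. So its annihilator in $H^2(X;\F_p)$ has dimension at most $c$. As
$I$ is primitive, $V$ injects into $H^2(X;\F_p)$. Hence the $\ell_i$ and
$\lambda_l$ together have rank at least $r-c$, and there are at most $2c$ forms
$\lambda_l$.
\end{proof}

Fix a lift of the action to the spin$^c$ structure $K$, and tensor with
$\mathcal L_y$ to get a lift to $K+2y$. Let $k_j(y)$ be the multiplicities of
\S\ref{index}. Since $(K+2y)^2=K^2$, they add up to $m$. The equivariant index
theorem \cite{AS} gives
\begin{equation}\label{kj}
 k_j(y)=\frac mp+\frac1p\sum_{q=1}^{p-1}\z^{-jq}
 \Big(\sum_{i=1}^n\tau_i(q)\,\z^{q\ell_i(y)}
      +\sum_{l=1}^s\sigma_l(q)\,\z^{q\lambda_l(y)}\Big).
\end{equation}
Near $P_i$ the spin$^c$ structure $K$ is the one defined by the complex
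coordinates, twisted by a character. So for some $w_i\in\Z_p$,
\[ \tau_i(q)=\frac{\z^{qw_i}}{(1-\z^{qa_i})(1-\z^{qb_i})} . \]
The contribution of $S_l$ is a root of unity times a linear combination of
$(K+2y)\cdot S_l$ and $S_l^2$, with coefficients determined by the rotation angle
of $g^q$. Because $y\cdot S_l=0$, the number $\sigma_l(q)$ does not depend on
$y$, and
\begin{equation}\label{sigma}
 |\sigma_l(q)|\le C\big(|S_l^2|+|K\cdot S_l|\big).
\end{equation}
In particular $k_j$ is a function on $V$. Each element of $V$ is represented by
a $y$ to which hypothesis (c) applies. Thus Proposition~\ref{window} yields
\begin{equation}\label{product}
 \prod_{j\in\Z_p}\ \prod_{d=0}^{p-2}\big(k_j(y)-m-d\big)=0
 \qquad\text{for all }y\in V .
\end{equation}

\section{Cancellation in Sums of Characters}\label{cancel}

Each factor in \eqref{product} is a linear combination of at most $Cr$ characters
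of a vector space of dimension $r$. The next lemma says that such a product can
vanish only if one of the factors, when restricted to a suitable subspace, loses
nearly all of any given independent set of characters. It is in the spirit of the
inverse Littlewood-Offord theorems \cite{TV}, and the subspace is found by the
sort of iteration used to prove regularity lemmas.

\begin{lem}\label{sparse}
Given positive integers $B,D$ and $0<\ve<1$, there is a $\rho_0$ with the
following property. Let $V$ be a finite dimensional $\F_p$-vector space, let
$x_1,\dots,x_\rho\in V^*$ be linearly independent with $\rho\ge\rho_0$, and let
$(\xi_\nu)$ be a family of at most $B\rho$ elements of $V^*$, repetitions
allowed. Suppose that the functions
\[ f_t(y)=\sum_\nu c_{t,\nu}\,\z^{\xi_\nu(y)},\qquad c_{t,\nu}\in\C,\quad
 t=1,\dots,D, \]
satisfy $f_1\cdots f_D=0$. Then there are a subspace $U\subset V^*$, an index
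$t$, and a set $A\subset\{1,\dots,\rho\}$ with $|A|\ge(1-\ve)\rho$, such that
\begin{enumerate}
\item[(a)] the $x_\alpha$, $\alpha\in A$, span distinct lines in $V^*/U$;
\item[(b)] for each $\alpha\in A$, the sum of the $c_{t,\nu}$ over all $\nu$ with
$\xi_\nu\equiv x_\alpha\pmod U$ is $0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $L=D^2+D$ and $\eta=\ve/4D$, and choose $\delta>0$ so that
\[ 2D^3D!\,B^{D-1}\delta<\tfrac12\eta^D . \]

{\em Step 1: the choice of $U$.} Call a subspace $U$ {\em closed} if any $L$ or
fewer of the $x_\alpha$ which lie outside $U$ are linearly independent modulo
$U$. Every $U$ is contained in a closed subspace of dimension at most $L\dim U$.
To see this, adjoin to $U$ a set of $x_\alpha$ which violates the condition, and
repeat. Each time, $\dim U$ grows by at most $L-1$, while the nonnegative integer
$\dim U-\#\{\alpha:x_\alpha\in U\}$ decreases.

Define the {\em $U$-weight} of $\nu$ to be the least number of $x_\alpha$ which,
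together with $U$, span a subspace containing $\xi_\nu$. If $D$ of them do not
suffice, let the weight be $D+1$. Enlarging $U$ never increases a weight. Start
with the closed subspace $U=0$. If there is a $u\in V^*$ such that passing from
$U$ to $U+\F_pu$ lowers the weights of more than $\delta\rho$ indices $\nu$,
replace $U$ by a closed subspace which contains $U+\F_pu$ and has dimension at
most $L(\dim U+1)$. The sum of all the weights is at most $(D+1)B\rho$, so this
can happen at most $(D+1)B/\delta$ times. We arrive at a closed subspace $U$,
of dimension bounded independently of $\rho$, such that
\begin{itemize}
\item[$(*)$] for each $u\in V^*$, passing from $U$ to $U+\F_pu$ lowers the
weights of at most $\delta\rho$ indices $\nu$.
\end{itemize}
All weights and congruences now refer to this $U$. Let
$A'=\{\alpha:x_\alpha\notin U\}$. For large $\rho$ we have
$|A'|\ge\rho-\dim U\ge(1-\ve/2)\rho$, and (a) holds for $A'$ since $U$ is closed.
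For $\alpha\in A'$ define $v_\alpha\in\C^D$ by
\[ v_\alpha(t)=\sum_{\xi_\nu\equiv x_\alpha}c_{t,\nu} . \]
It is enough to find a $t$ such that $v_\alpha(t)\ne0$ for fewer than
$\ve\rho/2$ indices $\alpha\in A'$. Assume that there is no such $t$.

{\em Step 2: many permanents are nonzero.} Let $Q\subset\C^D$ be a subspace of
least dimension such that at most $(D-\dim Q)\eta\rho$ of the $v_\alpha$ lie
outside $Q$. By minimality, for each proper subspace $Q'$ of $Q$, more than
$\eta\rho$ of the $v_\alpha$ lie in $Q\setminus Q'$. At most $\ve\rho/4$ of the
$v_\alpha$ lie outside $Q$; so by our assumption no coordinate vanishes
identically on $Q$. Hence some $v\in Q$ has all its coordinates nonzero, and the
permanent $\per(v,\dots,v)=D!\prod_tv(t)$ is nonzero. Thus $\per$ is a nonzero
multilinear form on $Q$. The vectors which, when placed in the first argument of
a nonzero multilinear form, give the zero form make up a proper subspace. Filling
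the arguments one at a time, we obtain at least $(\eta\rho)^D$ tuples
$(\alpha_1,\dots,\alpha_D)$ in $A'$ with
\begin{equation}\label{perm}
 \per(v_{\alpha_1},\dots,v_{\alpha_D})\ne0 .
\end{equation}
At most $D^2\rho^{D-1}$ of these have a repeated entry.

{\em Step 3: few permanents are nonzero.} Restrict the identity
$f_1\cdots f_D=0$ to the annihilator of $U$ in $V$. The characters of this
subspace are indexed by $V^*/U$, and they are linearly independent. So for
distinct $\alpha_1,\dots,\alpha_D\in A'$, the sum of $\prod_tc_{t,\nu_t}$ over
all solutions $(\nu_1,\dots,\nu_D)$ of
\begin{equation}\label{congruence}
 \xi_{\nu_1}+\cdots+\xi_{\nu_D}\equiv x_{\alpha_1}+\cdots+x_{\alpha_D}
\end{equation}
is zero. The solutions in which the $\xi_{\nu_t}$ are congruent to the
$x_{\alpha_t}$ in some order contribute exactly
$\per(v_{\alpha_1},\dots,v_{\alpha_D})$. If \eqref{perm} holds, there must
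therefore be some other solution; call it {\em exceptional}.

If $\nu$ has weight between $1$ and $D$, fix a shortest expression for $\xi_\nu$
modulo $U$ in terms of the $x_\alpha$, and call the set of $\alpha\in A'$ which
occur in it the {\em support} of $\nu$. Suppose that in a solution of
\eqref{congruence} all the $\nu_t$ have such weights and their supports are
pairwise disjoint. Then \eqref{congruence} is a relation modulo $U$ among at most
$L$ of the $x_\alpha$, $\alpha\in A'$. As $U$ is closed, the coefficients on the
two sides agree. So the $D$ supports are the singletons $\{\alpha_t\}$, each
with coefficient $1$, and the solution is not exceptional. Hence an exceptional
solution is of one of three kinds.
\begin{enumerate}
\item[(i)] Some $\nu_t$ has weight $0$. The left side of \eqref{congruence} then
takes one of at most $(B\rho)^{D-1}$ values in $V^*/U$.
\item[(ii)] Some $\nu_t$ has weight $D+1$. Fix $t$ and the other $D-1$ indices,
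and let $u$ be the sum of their $\xi$'s. By \eqref{congruence}, adjoining $u$
lowers the weight of $\nu_t$. By $(*)$ there are at most
$D\,\delta\rho\,(B\rho)^{D-1}$ such tuples $(\nu_1,\dots,\nu_D)$.
\item[(iii)] The supports of some $\nu_t$ and $\nu_{t'}$, $t\ne t'$, share an
element $\alpha$. Fix $t,t'$ and the indices other than $\nu_t$. There are at
most $D$ choices for $\alpha$, and adjoining $x_\alpha$ lowers the weight of
$\nu_t$. By $(*)$ there are at most $D^3\delta\rho\,(B\rho)^{D-1}$ such tuples.
\end{enumerate}
Since $L\ge2D$, the class in $V^*/U$ of the right side of \eqref{congruence}
determines the set $\{\alpha_1,\dots,\alpha_D\}$. Comparing with Step 2,
\[ (\eta\rho)^D-D^2\rho^{D-1}\le D!\,B^{D-1}\big(\rho^{D-1}+2D^3\delta\rho^D\big).\]
By the choice of $\delta$ this is false for large $\rho$.
\end{proof}

We also need to know what it means for the terms of two fixed points to cancel.

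\begin{lem}\label{pair}
Let $a,b,a',b'$ be nonzero mod $p$. If
\[ \frac{\z^w}{(1-\z^a)(1-\z^b)}+\frac{\z^{w'}}{(1-\z^{a'})(1-\z^{b'})}=0 \]
for some $w,w'$, then $\df(a,b)+\df(a',b')=0$.
\end{lem}

\begin{proof}
In $\F_p$ put $\mu=(a+b)/2$ and $\omega=(a-b)/2$, and define $\mu',\omega'$
likewise. Write $[x]=\z^x+\z^{-x}$. Then
$(1-\z^a)(1-\z^b)=\z^\mu([\mu]-[\omega])$. So the nonzero real numbers
$[\mu]-[\omega]$ and $[\omega']-[\mu']$ differ by a factor which is a power of
$\z$, and this factor must be $1$. That is,
\[ [\mu]+[\mu']=[\omega]+[\omega'] . \]
Every integral relation among the powers of $\z$ is a multiple of
$1+\z+\cdots+\z^{p-1}=0$. Our two sides have the same number of terms; so they
consist of the same terms. Since $\mu\ne\pm\omega$, we get $\omega'=\pm\mu$ and
$\mu'=\pm\omega$. Thus $(a',b')$ is $\pm(a,-b)$ or $\pm(-b,a)$.
\end{proof}

\section{The Pairing of the Fixed Points}\label{finish}

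We return to the action studied in \S\ref{basicsec}. Fix $0<\ve<1$. The constants
$C$ will not depend on $\ve$.

\begin{prop}\label{pairing}
If $r$ is sufficiently large in terms of $p$, $c$, and $\ve$, then all but at
most $C(\ve r+1)$ of the isolated fixed points can be grouped into disjoint pairs
such that
\begin{enumerate}
\item[(a)] $\df_i+\df_{i'}=0$ for each pair $\{P_i,P_{i'}\}$;
\item[(b)] $\ell_i\ne\ell_{i'}$ whenever $P_i$ and $P_{i'}$ belong to different
pairs.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{rank} we may number the points so that $\ell_1,\dots,\ell_\rho$ are
independent, where $\rho=r-3c$. Apply Lemma~\ref{sparse} to the $D=p(p-1)$
factors of \eqref{product}, written out as in \eqref{kj}, with
$x_\alpha=\ell_\alpha$. The family $(\xi_\nu)$ consists of $0$, the $q\ell_i$,
and the $q\lambda_l$, so by \eqref{smith} we can take $B=3p$. We obtain $U$, $A$,
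and a factor $k_j-m-d$.

Remove from $A$ those $\alpha$ for which $\ell_\alpha$ spans the same line in
$V^*/U$ as one of the $\lambda_l$. By Lemma~\ref{surfaces} there remain at least
$(1-\ve)(r-3c)-2c$ elements. For $\alpha\in A$, let $J_\alpha$ be the set of all
$i$ such that $\ell_i$ and $\ell_\alpha$ span the same line in $V^*/U$. These
sets are disjoint, and $\alpha\in J_\alpha$. For $i\in J_\alpha$ there is exactly
one $q_i\in\{1,\dots,p-1\}$ with $q_i\ell_i\equiv\ell_\alpha\pmod U$. Conclusion
(b) of Lemma~\ref{sparse} now reads
\begin{equation}\label{cancels}
 \sum_{i\in J_\alpha}\z^{-jq_i}\,\tau_i(q_i)=0 .
\end{equation}
No term of this sum is zero; so $|J_\alpha|\ge2$.

Take as pairs the sets $J_\alpha$ which have exactly two elements. Then (b) is
clear. Lemma~\ref{pair} applied to \eqref{cancels} gives (a), because
$\df(q_ia_i,q_ib_i)=\df_i$. Finally, $|J_\alpha|\le3(|J_\alpha|-2)$ when
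$|J_\alpha|\ge3$. So the number of unpaired points is at most $3(n-2|A|)$, and
this is at most $C(\ve r+1)$ since $n\le2r+c+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{basic}]
By Proposition~\ref{pairing}(a), $|\sum_i\df_i|\le C(\ve r+1)$. Then
\eqref{surfbound} and \eqref{sigma} show that the fixed surfaces contribute at
most $C(\ve r+1)$ in absolute value to the sum \eqref{kj}, for every $y$ and $j$.
The same is true of the unpaired points. It remains to estimate
\[ \Phi_q(y)=\sum_{P_i\ \text{paired}}\tau_i(q)\,\z^{q\ell_i(y)},
\qquad q=1,\dots,p-1 . \]
By Proposition~\ref{pairing}(b), no character of $V$ occurs in this sum more than
twice. By orthogonality of characters, the average of $|\Phi_q|^2$ over $V$ is at
most $2\sum_i|\tau_i(q)|^2\le Cr$. Summing over $q$, we find a $y\in V$ with
$|\Phi_q(y)|\le C\sqrt r$ for all $q$. For this $y$ and every $j$,
\[ k_j(y)\le\frac mp+C\big(\ve r+\sqrt r\,\big). \]
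Choose $\ve$ so that $C\ve<1/6$. Then choose $r_0$ so large that all of the above
applies and $C\sqrt r<r/6$ for $r\ge r_0$. Since $p\ge3$ and $r\le b^+<2m$, we
obtain
\[ k_j(y)<\frac m3+\frac r3<m \]
for every $j$. This contradicts \eqref{product}.
\end{proof}

\begin{thebibliography}{KKNY}

\bibitem[AS]{AS} M. Atiyah and I. Singer, {\em The index of elliptic operators:
III}, Ann. of Math. {\bf 87} (1968), 546--604.

\bibitem[ADK]{ADK} D. Auroux, S. Donaldson, and L. Katzarkov, {\em Luttinger
surgery along Lagrangian tori and non-isotopy for singular symplectic plane
curves}, Math. Ann. {\bf 326} (2003), 185--203.

\bibitem[BK]{BK} S. Baldridge and P. Kirk, {\em Constructions of small symplectic
$4$-manifolds using Luttinger surgery}, J. Differential Geom. {\bf 82} (2009),
317--361.

\bibitem[Ba]{Ba} D. Baraglia, {\em Equivariant Seiberg-Witten theory}, preprint,
2024.

\bibitem[BF]{BF} S. Bauer and M. Furuta, {\em A stable cohomotopy refinement of
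Seiberg-Witten invariants: I}, Invent. Math. {\bf 155} (2004), 1--19.

\bibitem[Br]{Br} G. Bredon, {\em Introduction to Compact Transformation Groups},
Academic Press, 1972.

\bibitem[C]{C} W. Chen, {\em Group actions on $4$-manifolds: some recent results
and open questions}, Proceedings of the G\"okova Geometry-Topology Conference
2009, International Press, 2010, 1--21.

\bibitem[CK]{CK} W. Chen and S. Kwasik, {\em Symmetries and exotic smooth
structures on a $K3$ surface}, J. Topology {\bf 1} (2008), 923--962.

\bibitem[E1]{E1} A. Edmonds, {\em Construction of group actions on
four-manifolds}, Trans. Amer. Math. Soc. {\bf 299} (1987), 155--170.

\bibitem[E2]{E2} A. Edmonds, {\em A survey of group actions on $4$-manifolds},
arXiv:0907.0454.

\bibitem[Fa]{Fa} F. Fang, {\em Smooth group actions on $4$-manifolds and
Seiberg-Witten invariants}, Internat. J. Math. {\bf 9} (1998), 957--973.

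\bibitem[FS1]{FS1} R. Fintushel and R. Stern, {\em Immersed spheres in
$4$-manifolds and the immersed Thom conjecture}, Turkish J. Math. {\bf 19}
(1995), 145--157.

\bibitem[FS2]{FS2} R. Fintushel and R. Stern, {\em Knots, links, and
$4$-manifolds}, Invent. Math. {\bf 134} (1998), 363--400.

\bibitem[FS3]{FS3} R. Fintushel and R. Stern, {\em Six lectures on four
$4$-manifolds}, Low Dimensional Topology, IAS/Park City Math. Ser. {\bf 15},
Amer. Math. Soc., 2009, 265--315.

\bibitem[Fr]{Fr} M. Freedman, {\em The topology of four-dimensional manifolds},
J. Differential Geom. {\bf 17} (1982), 357--453.

\bibitem[G]{G} R. Gompf, {\em A new construction of symplectic manifolds}, Ann.
of Math. {\bf 142} (1995), 527--595.

\bibitem[KKNY]{KKNY} T. Kato, D. Kishimoto, N. Nakamura, and K. Yasui, {\em Upper
bounds for virtual dimensions of Seiberg-Witten moduli spaces}, preprint, 2021.

\bibitem[Ki]{Ki} K. Kiyono, {\em Nonsmoothable group actions on spin
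$4$-manifolds}, Algebr. Geom. Topol. {\bf 11} (2011), 1345--1359.

\bibitem[KM]{KM} P. Kronheimer and T. Mrowka, {\em The genus of embedded surfaces
in the projective plane}, Math. Res. Lett. {\bf 1} (1994), 797--808.

\bibitem[LN]{LN} X. Liu and N. Nakamura, {\em Pseudofree $\Z/3$-actions on $K3$
surfaces}, Proc. Amer. Math. Soc. {\bf 135} (2007), 903--910.

\bibitem[MST]{MST} J. Morgan, Z. Szab\'o, and C. Taubes, {\em A product formula
for the Seiberg-Witten invariants and the generalized Thom conjecture}, J.
Differential Geom. {\bf 44} (1996), 706--788.

\bibitem[N]{N} N. Nakamura, {\em Mod $p$ vanishing theorem of Seiberg-Witten
invariants for $4$-manifolds with $\Z_p$-actions}, Asian J. Math. {\bf 10}
(2006), 731--748.

\bibitem[OS]{OS} P. Ozsv\'ath and Z. Szab\'o, {\em The symplectic Thom
conjecture}, Ann. of Math. {\bf 151} (2000), 93--124.

\bibitem[P]{P} V. Puppe, {\em Do manifolds have little symmetry?}, J. Fixed Point
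Theory Appl. {\bf 2} (2007), 85--96.

\bibitem[TV]{TV} T. Tao and V. Vu, {\em Inverse Littlewood-Offord theorems and
the condition number of random discrete matrices}, Ann. of Math. {\bf 169}
(2009), 595--632.

\bibitem[T1]{T1} C. Taubes, {\em The Seiberg-Witten invariants and symplectic
forms}, Math. Res. Lett. {\bf 1} (1994), 809--822.

\bibitem[T2]{T2} C. Taubes, {\em The Seiberg-Witten invariants and $4$-manifolds
with essential tori}, Geom. Topol. {\bf 5} (2001), 441--519.

\end{thebibliography}

\end{document}
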